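\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\BR}{\mathbb R}
\newcommand{\BE}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\BS}{\mathbb S}
\newcommand{\CE}{\mathcal E}
\newcommand{\CT}{\mathcal T}
\newcommand{\CP}{\mathcal P}
\newcommand{\CL}{\mathcal L}
\newcommand{\PM}{P_{MAT}}
\newcommand{\xc}{\mathsf{xc}}
\newcommand{\xcs}{\mathsf{xc}_{\mathrm{psd}}}
\newcommand{\prank}{\mathsf{rk}_{\mathrm{psd}}}
\newcommand{\hd}{\mathsf{head}}
\newcommand{\even}{\mathsf{even}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\be}{\mathbf e}
\newcommand{\rms}[1]{\|#1\|_{\mathrm{rms}}}

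\title{Lower Bounds for Semidefinite Approximations\\ of the Matching Polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for $\frac2n\le\eps\le1$, a semidefinite program that approximates the $n$-vertex matching polytope within a factor of $1+\eps$ has size at least $\binom{n}{\lfloor\alpha/\eps\rfloor}$, where $\alpha>0$ is an absolute constant. Up to the value of $\alpha$, this matches the linear program that keeps only the small odd set constraints. Sinha \cite{S18} proved such a bound for linear programs. For semidefinite programs, the recent work of OpenAI \cite{O26} gives $2^{\Omega(1/\eps)}$, which does not grow with $n$. We also obtain the optimal bound $\Delta^{\Omega(1/\eps)}$ for graphs of maximum degree $\Delta$. The new ingredient is a way to hide the partner of each matched vertex behind a random offset, together with a two-pass analysis of the resulting averages of positive semidefinite matrices.
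\end{abstract}

\section{Introduction}

A polytope with exponentially many facets may still be the shadow of a much simpler set. The \emph{extension complexity} $\xc(K)$ of a polytope $K$ is the least number of facets of a polytope that projects onto $K$. Semidefinite programming offers a larger supply of simple sets. Write $\BS^r_+$ for the cone of real $r\times r$ positive semidefinite (psd) matrices. A \emph{semidefinite extended formulation of size $r$} of a convex set $K$ is a representation $K=\psi(\CL\cap\BS^r_+)$, with $\CL$ an affine space of symmetric matrices and $\psi$ an affine map. The least such $r\ge1$ is denoted by $\xcs(K)$. Diagonal matrices recover linear programs, so $\xcs(K)\le\xc(K)$.

Since the work of Yannakakis \cite{Y91}, the matching polytope has been a central test case for these notions. For a graph $H$, let $\PM(H)$ be the convex hull of the indicator vectors of its matchings, and write $\PM(n)$ when $H$ is the complete graph on $n$ vertices. Let $\delta(v)$ be the set of edges at $v$ and $E_H(U)$ the set of edges inside $U$. Edmonds \cite{E65} proved that
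\[
\PM(H)=\Big\{x\ge0~\Big|~x(\delta(v))\le1\text{ for all }v;\ \ x(E_H(U))\le\tfrac{|U|-1}2\text{ for all }U\text{ of odd size}\Big\}.
\]
Rothvo{\ss} \cite{R14} showed that $\xc(\PM(n))=2^{\Omega(n)}$, and Braun and Pokutta \cite{BP15} showed that the bound survives a relative error of order $1/n$.

Our subject is the trade-off between size and accuracy. A convex set $K$ is a \emph{$(1+\eps)$ approximation} of $\PM(n)$ if $\PM(n)\subseteq K\subseteq(1+\eps)\PM(n)$. One such set is obtained by keeping only the odd set constraints with $|U|\le1+1/\eps$. For $\frac2n\le\eps\le1$ it has at most $(\eps n)^{3/\eps}$ inequalities (Appendix \ref{sec:upper}). Sinha proved that no linear program does substantially better.

\begin{thm}[\cite{S18}]\label{thm:sinha}
There is a constant $\alpha>0$ such that for $\frac2n\le\eps\le1$, every polytope $K$ that is a $(1+\eps)$ approximation of $\PM(n)$ has $\xc(K)\ge\binom n{\alpha/\eps}$.
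\end{thm}

Lower bounds for unrestricted semidefinite formulations of matching are very recent. OpenAI \cite{O26} proved that the odd cut slack matrix of the perfect matching polytope has psd rank $2^{\Omega(n)}$, even after a fixed constant in $(0,1)$ is added to every entry. Applying this to a clique on $\Theta(1/\eps)$ vertices gives the following.

\begin{thm}[consequence of \cite{O26}]\label{thm:openai}
For $\frac2n\le\eps\le1$, every $(1+\eps)$ approximation $K$ of $\PM(n)$ has $\xcs(K)\ge2^{\Omega(1/\eps)}$.
\end{thm}

This is the strongest bound for semidefinite programs that we know of, and it is tight for $\eps=\Theta(1/n)$. It is superpolynomial only when $\eps=o(1/\log n)$, and it leaves room for an approximation scheme of size $2^{O(1/\eps)}n^2$.

The gap cannot be closed by carrying over the reduction in \cite{S18}. That proof rests on a lopsided version of unique disjointness, which is easy for semidefinite programs: the matrix $(1-|x\cap y|)^2$, with $x,y\subseteq[n]$, has psd rank at most $n+1$ \cite{FMPTW15}.

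\subsection{Our Results}

We prove that the bound of Theorem \ref{thm:sinha} holds for all semidefinite programs, over the whole range of $\eps$.

\begin{thm}\label{thm:main}
There is an absolute constant $\alpha>0$ such that the following holds for all $n\ge3$ and $\frac2n\le\eps\le1$. If $K$ is convex and $\PM(n)\subseteq K\subseteq(1+\eps)\PM(n)$, then
\[
\xcs(K)\ge(\eps n)^{\alpha/\eps}\qquad\text{and}\qquad\xcs(K)\ge\binom n{\lfloor\alpha/\eps\rfloor}.
\]
\end{thm}

The smallest semidefinite $(1+\eps)$ approximation therefore has size $(\eps n)^{\Theta(1/\eps)}$. In particular, the size is superpolynomial whenever $\eps\to0$, and no scheme of size $f(\eps)\,n^{o(1/\eps)}$ exists for any function $f$. Theorem \ref{thm:main} implies Theorems \ref{thm:sinha} and \ref{thm:openai}, and its proof invokes neither. We do not determine the best $\alpha$, so semidefinite programs may still save a constant factor in the exponent over linear programs.

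We derive Theorem \ref{thm:main} from a stronger statement about sparse graphs and unweighted objectives. Let $\nu(H[U])$ be the size of a maximum matching in the subgraph induced by $U$.

\begin{thm}\label{thm:degree}
There are absolute constants $\alpha_0,\eps_0>0$ and $\Delta_0\ge2$ with the following property. For all $0<\eps\le\eps_0$ and $\Delta\ge\Delta_0$, there is a graph $H$ with maximum degree at most $\Delta$ and at most $\Delta/\eps$ vertices, such that every convex set $K\supseteq\PM(H)$ satisfying
\[
x(E_H(U))\le(1+\eps)\,\nu(H[U])\qquad\text{for all }x\in K\text{ and }U\subseteq V(H)
\]
has $\xcs(K)\ge\Delta^{\alpha_0/\eps}$.
\end{thm}

This is also optimal up to the constant in the exponent, since every such graph has a linear $(1+\eps)$ approximation of size $\Delta^{O(1/\eps)}$ (Appendix \ref{sec:upper}).

\subsection{Other Related Work}

Lee, Raghavendra and Steurer \cite{LRS15} introduced the method of bounding psd rank through sum-of-squares degree, which we follow. They applied it to matrices in which one player's input selects a few coordinates of the other's, a structure used for linear programs in \cite{CLRS13,KMR17}. Kothari and Lin \cite{KL26} recently sharpened the method and obtained $\exp(\Omega(n/\log^2n))$ lower bounds for approximating constraint satisfaction problems. These results do not address the matching polytope.

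For matching, Braun et al.\ \cite{BBH17} proved exponential lower bounds for symmetric semidefinite programs. Kaniewski, Lee and de Wolf \cite{KLW15} showed that the slack matrix is entrywise very close to a matrix of subexponential psd rank. The degree lower bound we use is due to Grigoriev \cite{G01}, and translations of parity constraints into matching constraints go back to \cite{BGIP01,G01}.

The work closest to ours is \cite{O26}, and two of our ideas appear there. One is to plant an inconsistent parity system on an expander inside the matching slack matrix. The other is to average a psd-valued function over one independent block at a time, while controlling the Frobenius norm of a weighted Gram matrix. Our Claim \ref{claim:first} is a variant of the product averaging theorem of \cite{O26}, proved with a classical inequality for matrix square roots \cite{PS70,A88} in place of their splitting lemma. The idea of exploiting odd sets that are much smaller than the graph is from \cite{S18}. What is new here is the construction with hidden offsets, and the second averaging pass (Claim \ref{claim:second}), which handles a block whose address is determined by other blocks.

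\subsection{Organization}

Section \ref{sec:overview} explains the ideas informally. Section \ref{sec:slack} reduces both theorems to a bound on the psd rank of a slack matrix, and Section \ref{sec:prelim} collects the tools. Section \ref{sec:lower} constructs the hard graph and proves the rank bound from one technical lemma, which is proved in Section \ref{sec:mainlemma}.

\section{Overview of Techniques}\label{sec:overview}

Let Alice hold an odd set $U$ of size $k=\Theta(1/\eps)$ and let Bob hold a matching $M$. A small semidefinite formulation gives small psd matrices $A_U$ and $B_M$ such that $\tr(A_UB_M)$ is the slack of a slightly relaxed odd set constraint.

We take a cubic expander $G$ with $\Theta(k)$ vertices and an odd number of edges. Every orientation $z$ of $G$ has a vertex of even in-degree, but sums of squares need degree $\Omega(k)$ to certify this. For fixed $U$, we design a distribution on matchings for each $z$, under which the slack counts the vertices of even in-degree. We then show that the average of $B_M$, as a function of $z$, is a square whose terms of degree $d$ carry a weight $(n/k)^{-\Omega(d)}$. Unless the matrices have size $(n/k)^{\Omega(k)}$, the terms of degree $\Omega(k)$ are negligible, and dropping them produces a certificate that cannot exist.

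\subsection{Table Lookups}

Suppose Bob holds a random table $T$ with $m$ entries, Alice holds an address $c\in[m]$, and $X(T)$ is a psd matrix. For a typical address, conditioning on $T(c)=\xi$ changes the average of $X$ by a relative amount $O(m^{-1/2})$. The square root of the average then changes little as well, so we can write
\[
\BE[X\mid T(c)=\xi]=(F_*+\theta F_\xi)^\top(F_*+\theta F_\xi),
\]
where $\theta$ is polynomially small in $m$ and the matrices $F_*,F_\xi$ are of moderate norm.

We record this by the Gram matrix of $F_*$ and the $F_\xi$. It is again a psd matrix, with one more tensor factor, which we call a \emph{register}. The step can therefore be repeated for the next table. No estimate depends on the dimension, and each table costs only a constant factor in norm.

\subsection{Matching Slack Matrix}

In \cite{O26}, each vertex of the expander becomes a cell, and Alice's set contains about half of each cell. Larger cells give better averaging but also larger odd sets. We need the averaging to improve with $n$ while $|U|$ stays fixed.

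We replace each vertex $v$ of $G$ by $m$ triangles, whose corners we call \emph{ports}, and each edge $e$ by a large set of \emph{hubs}. Alice takes one triangle $b_v$ for every vertex and one hub $a_e$ for every edge. To orient $e$ towards $v$, Bob should match the hub $a_e$ to a port of the triangle $b_v$.

Deciding which ports of a triangle are matched to hubs is a table lookup at the address $b_v$. Deciding \emph{which hub} a port receives is a second lookup, and here the address is no longer fresh. After the first lookup our matrix depends on $b$. It may well record the hubs assigned to Alice's ports, in which case comparing them with $a_e$ reveals the orientation of $e$.

To avoid this, Bob assigns $\ell$ candidate hubs to every port. An \emph{offset} in $[\ell]$, stored in the first table, says which candidate is used. The first lookup puts the offset in a register of small weight, so apart from a small error our matrix does not depend on it. The second lookup then behaves as if its address were uniform among $\ell$ possibilities. The price is a larger alphabet in the first lookup, which we pay by taking $m$ to be a large power of $\ell$. Throughout, Alice's set has just three vertices per edge of $G$.

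\section{Slack Matrices and Positive Semidefinite Rank}\label{sec:slack}

The \emph{psd rank} $\prank(S)$ of a non-negative matrix $S$ is the least $r\ge1$ for which there are $A_i,B_j\in\BS^r_+$ with $S_{ij}=\tr(A_iB_j)$. We use the following form of the factorization theorem \cite{FMPTW15,GPT13}. A proof is included in Appendix \ref{sec:proofs}.

\begin{thm}\label{thm:fact}
Let $K$ be convex, let $x_1,\dots,x_s\in K$, and let $\langle c_i,x\rangle\le d_i$, for $i\in[t]$, be inequalities valid on $K$. The matrix $S_{ij}=d_i-\langle c_i,x_j\rangle$ satisfies $\prank(S)\le\xcs(K)+1$.
\end{thm}

\subsection*{Slack Matrix for the Matching Polytope}

For a graph $H$, an odd integer $k$ and $0\le\beta<1$, let $S=S(H,k,\beta)$ be the matrix with a row for each set $U$ of $k$ vertices, a column for each matching $M$ of $H$, and entries
\begin{equation}\label{eq:slack}
S_{UM}=\frac{k-1+\beta}2-|M\cap E_H(U)|.
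\end{equation}
All entries lie in $[0,k/2]$. The rest of the paper is devoted to the following bound.

\begin{thm}\label{thm:rank}
There are absolute constants $\gamma>0$ and $h_0$ such that for every odd $h\ge h_0$ and every integer $\lambda\ge2$, there is a graph $H$ with at most $12h\lambda^{52}$ vertices and maximum degree at most $4\lambda^{52}$ for which
\[
\prank\big(S(H,9h,\beta)\big)\ge(1-\beta)\big(2^{-28}\lambda^{\gamma/5}\big)^h\qquad\text{for all }0\le\beta<1.
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
Let $h$ be the largest odd integer with $9h\le\frac1{2\eps}$, and let $\lambda=\lfloor(\Delta/4)^{1/52}\rfloor$. If $\eps_0$ is small enough and $\Delta_0$ is large enough, then $h\ge\max\{h_0,\frac1{36\eps}\}$ and $\lambda\ge\max\{2,\Delta^{1/53}\}$. The graph $H$ of Theorem \ref{thm:rank} has maximum degree at most $\Delta$ and at most $3h\Delta\le\Delta/\eps$ vertices.

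Put $k=9h$. Since $\eps k\le\frac12$, every $x\in K$ and every set $U$ of $k$ vertices satisfy
\[
x(E_H(U))\le(1+\eps)\frac{k-1}2\le\frac{k-1+1/2}2.
\]
Theorem \ref{thm:fact} gives $\prank(S(H,k,\frac12))\le\xcs(K)+1\le2\xcs(K)$. Hence, for large enough $\Delta_0$,
\[
\xcs(K)\ge\tfrac14\big(2^{-28}\Delta^{\gamma/265}\big)^h\ge\Delta^{\gamma h/300}\ge\Delta^{\gamma/(10800\eps)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\eps'=\max\{\eps,\Delta_0/n\}$. As $\eps\ge2/n$, we have $\eps\le\eps'\le\Delta_0\eps/2$.

Suppose first that $\eps'\le\eps_0$, and apply Theorem \ref{thm:degree} with $\eps'$ and $\Delta=\eps'n$. The resulting graph $H$ has at most $n$ vertices, so we may regard it as a subgraph of the complete graph. The projection of $K$ onto the edges of $H$ lies between $\PM(H)$ and $(1+\eps')\PM(H)$, and projecting does not increase $\xcs$. Therefore
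\[
\xcs(K)\ge(\eps'n)^{\alpha_0/\eps'}\ge(\eps n)^{2\alpha_0/(\Delta_0\eps)}.
\]

If $\eps'>\eps_0$, then $\eps_0/(\Delta_0\eps)<\frac12$. The set $K$ has dimension $\binom n2$ and $\BS^r_+$ has dimension $\binom{r+1}2$, so
\[
\xcs(K)\ge n-1\ge\sqrt n\ge(\eps n)^{\eps_0/(\Delta_0\eps)}.
\]
This proves the first bound. For the second, note that for $0<\alpha<1$ and $\eps n\ge2$,
\[
\binom n{\lfloor\alpha/\eps\rfloor}\le\Big(\frac{\mathrm e\,\eps n}\alpha\Big)^{\alpha/\eps}\le(\eps n)^{\alpha(1+\log_2(\mathrm e/\alpha))/\eps}.
\]
Since $\alpha(1+\log_2(\mathrm e/\alpha))\to0$ as $\alpha\to0$, it suffices to decrease $\alpha$.
\end{proof}

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Matrices and Averages}

All matrices are real, and $\|\cdot\|$ is the Frobenius norm (the Euclidean norm on vectors). A psd matrix $X$ has a psd square root $\sqrt X$ and satisfies $\|X\|\le\tr X$. Variables under an expectation are independent and uniform on their finite ranges unless we condition. For a matrix-valued function $X$ we write $\rms X=(\BE\|X\|^2)^{1/2}$, where the average is over all arguments of $X$. If $a$ is a vector indexed by a set and $F$ is a subset, then $a_F$ is the restriction of $a$ to $F$.

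The next inequality is a special case of a theorem of Ando \cite{A88}. The short proof in Appendix \ref{sec:proofs} follows Powers and St{\o}rmer \cite{PS70}.

\begin{prop}\label{prop:sqrt}
If $X$ and $Y$ are psd, then $\|(\sqrt X-\sqrt Y)^2\|\le\|X-Y\|$.
\end{prop}

\subsection{Registers}

For a finite set $\Gamma$, a \emph{$\Gamma$-register} is a Euclidean space with orthonormal basis consisting of $\be_*$ and $\be_\xi$ for $\xi\in\Gamma$. For $0<\theta\le1$ and $\xi\in\Gamma$, define
\[
\varphi_\theta(\xi)=\be_*+\theta\,\be_\xi.
\]
If $X$ is a matrix on $\BR^p\otimes\BR^q$ and $u\in\BR^q$, the \emph{contraction} of $X$ with $u$ is the $p\times p$ matrix
\[
X[u]=(I\otimes u)^\top X(I\otimes u).
\]
Contraction preserves positive semidefiniteness. It is linear in $X$, so it commutes with averaging, and contractions of different tensor factors commute with each other. Our registers will have names, so their order in a tensor product plays no role.

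The first lemma stores a family of nearby psd matrices in new registers.

\begin{lemma}\label{lem:store}
Let $d\ge1$ and $0<\theta\le1$. Let $X_*$ and $X_\xi$, for $\xi\in\Gamma^d$, be psd matrices on $\BR^p$. There is a psd matrix $L$ on the tensor product of $\BR^p$ with $d$ $\Gamma$-registers such that
\[
L[\varphi_\theta(\xi_1)\otimes\dots\otimes\varphi_\theta(\xi_d)]=X_\xi\ \text{ for all }\xi\in\Gamma^d,
\qquad
\|L\|\le\|X_*\|+\theta^{-2d}\sum_{\xi\in\Gamma^d}\|X_\xi-X_*\|.
\]
\end{lemma}

\begin{proof}
Let $F$ be a row of $p\times p$ blocks $F_w$, indexed by $w\in(\Gamma\cup\{*\})^d$, where
\[
F_{(*,\dots,*)}=\sqrt{X_*},\qquad F_\xi=\theta^{-d}\big(\sqrt{X_\xi}-\sqrt{X_*}\big)\ \text{ for }\xi\in\Gamma^d,
\]
and all other blocks are zero. Then
\[
F\big(I\otimes\varphi_\theta(\xi_1)\otimes\dots\otimes\varphi_\theta(\xi_d)\big)=F_{(*,\dots,*)}+\theta^dF_\xi=\sqrt{X_\xi},
\]
so $L=F^\top F$ has the required contractions. Moreover,
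\[
\|L\|=\|FF^\top\|=\Big\|X_*+\theta^{-2d}\sum_\xi\big(\sqrt{X_\xi}-\sqrt{X_*}\big)^2\Big\|.
\]
The triangle inequality and Proposition \ref{prop:sqrt} finish the proof.
\end{proof}

The second lemma says that a matrix depends only weakly on a value read from registers of small weight.

\begin{lemma}\label{lem:read}
Let $X$ be a matrix on the tensor product of $\BR^p$ with two $\Gamma$-registers. For $0<\eta\le1$ and $\xi\in\Gamma$,
\[
\|X[\be_*\otimes\be_*]\|\le\|X\|\qquad\text{and}\qquad
\big\|X[\varphi_\eta(\xi)\otimes\varphi_\eta(\xi)]-X[\be_*\otimes\be_*]\big\|\le6\eta\|X\|.
\]
\end{lemma}

\begin{proof}
The matrix $I\otimes u$ has operator norm $\|u\|$, which gives the first bound. Let $u=\varphi_\eta(\xi)\otimes\varphi_\eta(\xi)$ and $u_*=\be_*\otimes\be_*$. Then $\|u\|=1+\eta^2\le2$ and $\|u-u_*\|^2=2\eta^2+\eta^4\le4\eta^2$. The second bound follows from
\[
X[u]-X[u_*]=(I\otimes(u-u_*))^\top X(I\otimes u)+(I\otimes u_*)^\top X(I\otimes(u-u_*)).\qedhere
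\]
\end{proof}

\subsection{Revealing a Random Coordinate}

The following standard estimate is proved in Appendix \ref{sec:proofs}.

\begin{lemma}\label{lem:var}
Let $y_1,\dots,y_t$ be drawn uniformly from a finite set $\Gamma$, either independently or without replacement. Let $X$ be a random matrix on the same finite probability space. Then
\[
\BE_{i\in[t],\,\xi\in\Gamma}\big\|\BE[X\mid y_i=\xi]-\BE X\big\|^2\le\frac2t\,\BE\|X\|^2.
\]
\end{lemma}

\subsection{Parity Constraints on Expanders}

For a set $W$ of vertices, let $\delta(W)$ be the set of edges leaving $W$.

\begin{fact}[\cite{B88}]\label{fact:expander}
There are constants $\gamma>0$ and $h_0\ge2$ such that for every integer $h\ge h_0$, some simple cubic graph $G=(V,E)$ on $2h$ vertices satisfies $|\delta(W)|\ge\gamma|W|$ for all $W\subseteq V$ with $|W|\le h$.
\end{fact}

For each edge $e$ of $G$, name its two endpoints $\hd(e,+1)$ and $\hd(e,-1)$ arbitrarily. A vector $z\in\{\pm1\}^E$ is then an orientation, in which $e$ points to $\hd(e,z_e)$. Let $\even(z)$ be the number of vertices of even in-degree. The next lemma is Grigoriev's degree lower bound \cite{G01} in the form we need. It too is proved in Appendix \ref{sec:proofs}.

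\begin{lemma}\label{lem:pseudo}
For $G$ as in Fact \ref{fact:expander}, there is a linear functional $\pE$ on the real functions on $\{\pm1\}^E$ such that
\begin{enumerate}
\item[(a)] $\pE[1]=1$ and $\pE[\even]=0$;
\item[(b)] $\pE[p^2]\ge0$ for every polynomial $p$ of degree at most $\gamma h/5$;
\item[(c)] $|\pE[g]|\le1$ whenever $g$ is the indicator function of a subcube.
\end{enumerate}
\end{lemma}

\section{Lower Bounds on Positive Semidefinite Rank}\label{sec:lower}

We now prove Theorem \ref{thm:rank}. Fix an odd $h\ge h_0$ and a graph $G=(V,E)$ from Fact \ref{fact:expander}, so that $|V|=2h$ and $|E|=3h$. Set
\[
k=9h,\qquad\ell=\lambda^4,\qquad m=\lambda^{48},\qquad N=2m\ell,\qquad\theta=\lambda^{-1},\qquad\Sigma=\{\pm1\}\times[\ell].
\]

\subsection{The Hard Graph}

The graph $H$ has a \emph{port} $(e,v,c)$ for every $e\in E$, $v\in e$ and $c\in[m]$, and a \emph{hub} $(e,i)$ for every $e\in E$ and $i\in[N]$. For each $v$ and $c$, the three ports $(e,v,c)$ with $e\ni v$ form a triangle. Each port $(e,v,c)$ is also joined to all $N$ hubs $(e,i)$. There are no other edges. Thus $H$ has $6hm(1+\ell)\le12h\lambda^{52}$ vertices and maximum degree $N+2\le4\lambda^{52}$.

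\paragraph{Odd sets.} For $b\in[m]^V$ and $a\in[N]^E$, let
\[
U(b,a)=\{(e,v,b_v)\mid e\in E,\ v\in e\}\cup\{(e,a_e)\mid e\in E\}.
\]
This set has $3|E|=k$ vertices, and $k$ is odd.

\paragraph{Matchings.} Choose the following objects uniformly and independently:
\begin{itemize}
\item for each $v\in V$, a table $T_v:[m]\to\Sigma^{\delta(v)}$;
\item for each $e\in E$, a bijection $\pi_e:e\times[m]\times[\ell]\to[N]$, where $e$ is viewed as the set of its two endpoints.
\end{itemize}
They determine a matching $M(T,\pi)$ as follows. The \emph{label} of the port $(e,v,c)$ is the $e$-coordinate $(s,t)\in\Sigma$ of $T_v(c)$, and we call $t$ its \emph{offset}. The port is \emph{active} if $\hd(e,s)=v$, and in that case it is matched to the hub $(e,\pi_e(v,c,t))$. In each triangle with at least two inactive ports, the first two of them in some fixed order are matched to each other. This is a matching because every $\pi_e$ is injective.

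\paragraph{Planting an orientation.} Given $b$ and $a$ as above, offsets $j\in[\ell]^E$ and an orientation $z\in\{\pm1\}^E$, define the events
\begin{align*}
\CT_v&:\quad T_v(b_v)=\big((z_e,j_e)\big)_{e\in\delta(v)},\\
\CP_e&:\quad\pi_e(v,b_v,j_e)=a_e,\ \text{ where }v=\hd(e,z_e).
\end{align*}
Let $\CT=\bigcap_v\CT_v$ and $\CE(b,a,j,z)=\CT\cap\bigcap_e\CP_e$. The event $\CT_v$ concerns only $T_v$, and $\CP_e$ concerns only $\pi_e$. So these events are independent, and each has positive probability.

Finally, take one $\{\pm1\}$-register for each edge of $G$ and put
\[
\Phi(z)=\bigotimes_{e\in E}\varphi_\theta(z_e).
\]
We can now state the main technical lemma. Its proof is in Section \ref{sec:mainlemma}.

\begin{lemma}\label{lem:main}
Let $B(T,\pi)\in\BS^r_+$ be arbitrary. There are psd matrices $L(b,a,j)$, acting on the tensor product of $\BR^r$ with the $|E|$ edge registers, such that
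\[
L(b,a,j)[\Phi(z)]=\BE_{T,\pi}\big[B(T,\pi)\mid\CE(b,a,j,z)\big]\qquad\text{for all }b,a,j,z,
\]
and $\rms L\le16^{|V|+|E|}\,\rms B$.
\end{lemma}

\subsection{Positive Semidefinite Rank of the Matching Slack Matrix}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Let $S=S(H,k,\beta)$ and $r=\prank(S)$, and define
\[
f(z)=\frac{\even(z)-1+\beta}2.
\]
We use three claims, which are proved below.

\begin{claim}\label{claim:plant}
If $(T,\pi)\in\CE(b,a,j,z)$, then $S_{U(b,a),M(T,\pi)}=f(z)$.
\end{claim}

\begin{claim}\label{claim:scale}
There are $A(b,a),B(T,\pi)\in\BS^r_+$ with $\tr(A(b,a)B(T,\pi))=S_{U(b,a),M(T,\pi)}$ such that $\BE\|A\|\le r$ and $\|B(T,\pi)\|\le k/2$ for all $T,\pi$.
\end{claim}

\begin{claim}\label{claim:large}
If $Q$ is psd and $\Phi(z)^\top Q\,\Phi(z)=f(z)$ for all $z$, then $\|Q\|\ge\frac{1-\beta}2\cdot27^{-h}\lambda^{\gamma h/5}$.
\end{claim}

Apply Lemma \ref{lem:main} to the function $B$ of Claim \ref{claim:scale}. Since $|V|+|E|=5h$, we get $\BE\|L\|\le\kappa$ with $\kappa=2^{20h}k/2$. Hence some triple $(b,a,j)$ satisfies $\|A(b,a)\|/r+\|L(b,a,j)\|/\kappa\le2$. Fix this triple and drop it from the notation. By the AM--GM inequality, $\|A\|\,\|L\|\le r\kappa$.

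View $L$ as an array of $r\times r$ blocks $L_{ww'}$, where $w,w'\in\{*,+1,-1\}^E$, and define $Q_{ww'}=\tr(AL_{ww'})$. The matrix $Q$ is symmetric, and $u^\top Qu=\tr(A\,L[u])\ge0$ for every $u$, so $Q$ is psd. The Cauchy--Schwarz inequality in each block gives $\|Q\|\le\|A\|\,\|L\|\le r\kappa$. By Lemma \ref{lem:main} and Claim \ref{claim:plant},
\[
\Phi(z)^\top Q\,\Phi(z)=\BE_{T,\pi}\big[\tr(AB(T,\pi))\mid\CE(b,a,j,z)\big]=f(z)\qquad\text{for all }z.
\]
Claim \ref{claim:large} now yields
\[
r\ge\frac{(1-\beta)\lambda^{\gamma h/5}}{k\cdot27^h\cdot2^{20h}}\ge(1-\beta)\big(2^{-28}\lambda^{\gamma/5}\big)^h,
\]
where we used $k=9h\le9^h$ and $9\cdot27\le2^8$.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:plant}]
Write $U=U(b,a)$ and $M=M(T,\pi)$. We count the vertices of $U$ that are not matched inside $U$.

By $\CT$, both ports of $U$ that belong to an edge $e$ have the label $(z_e,j_e)$. Exactly one of them is active, namely the one at $\hd(e,z_e)$, and by $\CP_e$ it is matched to the hub $(e,a_e)\in U$. So all hubs and all active ports of $U$ are matched inside $U$.

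If $v$ has in-degree $d$, then the triangle of $U$ at $v$ has $3-d$ inactive ports. All of them are matched inside the triangle when $d$ is odd, and exactly one is left unmatched when $d$ is even. Thus $2|M\cap E_H(U)|=k-\even(z)$, and the claim follows from \eqref{eq:slack}.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:scale}]
Take a factorization $S_{UM}=\tr(A_UB_M)$ of size $r$, and let $\bar A=\BE_{b,a}A_{U(b,a)}$. Let $R=\sqrt{\bar A}$, and let $R^+$ be its pseudoinverse. Define
\[
A(b,a)=R^+A_{U(b,a)}R^+,\qquad B(T,\pi)=R\,B_{M(T,\pi)}R.
\]
The range of each $A_{U(b,a)}$ lies in the range of $\bar A$, so the traces of the products are unchanged. We have $\BE\|A\|\le\BE\tr A=\operatorname{rank}\bar A\le r$. Also,
\[
\|B(T,\pi)\|\le\tr\big(\bar AB_{M(T,\pi)}\big)=\BE_{b,a}S_{U(b,a),M(T,\pi)}\le k/2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:large}]
For $w\in\{*,+1,-1\}^E$, let $|w|$ be the number of coordinates different from $*$. The coordinate $\Phi_w(z)$ equals $\theta^{|w|}$ if $z$ agrees with $w$ on those coordinates, and is zero otherwise. In particular, $\Phi_w$ has degree $|w|$. A product $\Phi_w\Phi_{w'}$ is either zero or $\theta^{|w|+|w'|}$ times the indicator function of a subcube.

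Put $D=\gamma h/5$. By Lemma \ref{lem:pseudo}(a),
\[
-\frac{1-\beta}2=\pE[f]=\sum_{w,w'}Q_{ww'}\,\pE[\Phi_w\Phi_{w'}].
\]
The principal submatrix of $Q$ on $\{w:|w|\le D\}$ is psd. So $\sum_{|w|,|w'|\le D}Q_{ww'}\Phi_w\Phi_{w'}$ is a sum of squares of polynomials of degree at most $D$, and by Lemma \ref{lem:pseudo}(b) its contribution is non-negative.

There are at most $9^{|E|}$ other pairs $(w,w')$. For each of them, $|\pE[\Phi_w\Phi_{w'}]|\le\theta^D$ by Lemma \ref{lem:pseudo}(c). By Cauchy--Schwarz, their total contribution is at least $-3^{|E|}\theta^D\|Q\|$. Hence $\frac{1-\beta}2\le27^h\lambda^{-\gamma h/5}\|Q\|$.
\end{proof}

\section{Proof of Main Technical Lemma (Lemma \ref{lem:main})}\label{sec:mainlemma}

Set $\eta=\lambda^{-2}$. Besides the edge registers, we use one $\Sigma$-register for each pair $(e,v)$ with $v\in e$, which we call a \emph{port register}. There are three port registers at each vertex of $G$ and two on each edge.

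The proof makes two passes. The first averages over the tables and stores the labels of Alice's ports in the port registers, with the small weight $\eta$.

\begin{claim}\label{claim:first}
There is a psd-valued function $Y(b,\pi)$, acting on $\BR^r$ and all port registers, with $\rms Y\le16^{|V|}\rms B$ and the following property. For all $b,\pi,j,z$, contracting every port register $(e,v)$ of $Y(b,\pi)$ with $\varphi_\eta(z_e,j_e)$ gives $\BE_T[B(T,\pi)\mid\CT]$.
\end{claim}

The second pass averages over the bijections. For one edge at a time, it trades the two port registers for a single edge register.

\begin{claim}\label{claim:second}
For every $F\subseteq E$ there is a psd-valued function $L_F(b,a_F,j_F,\pi_{E\setminus F})$, acting on $\BR^r$, the edge registers of the edges in $F$, and the port registers on the edges outside $F$, such that:
\begin{enumerate}
\item[(a)] For all $b,a,j,z$ and $\pi_{E\setminus F}$, contracting each edge register $e\in F$ with $\varphi_\theta(z_e)$, and each port register $(e,v)$, $e\notin F$, with $\varphi_\eta(z_e,j_e)$, gives
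\[
\BE_{T,\pi_F}\Big[B(T,\pi)~\Big|~\CT\cap\bigcap_{e\in F}\CP_e\Big].
\]
\item[(b)] $\rms{L_F}\le16^{|V|+|F|}\,\rms B$.
\end{enumerate}
\end{claim}

Lemma \ref{lem:main} is the case $F=E$. Note that $L_F$ is not a function of $z$, nor of the offsets $j_e$ with $e\notin F$. These enter only through the contractions, and this is what keeps the next offset fresh.

\begin{proof}[Proof of Claim \ref{claim:first}]
By induction on $|W|$, we construct for $W\subseteq V$ a psd-valued function $Y_W(b_W,T_{V\setminus W},\pi)$ acting on $\BR^r$ and the port registers at the vertices of $W$. It will satisfy $\rms{Y_W}\le16^{|W|}\rms B$, and contracting each of its registers $(e,v)$ with $\varphi_\eta(z_e,j_e)$ will give
\begin{equation}\label{eq:firstinv}
\BE_{T_W}\Big[B(T,\pi)~\Big|~\bigcap_{v\in W}\CT_v\Big].
\end{equation}
We start with $Y_\varnothing=B$ and end with $Y=Y_V$.

Let $v\notin W$ and $W'=W\cup\{v\}$. Fix all arguments of $Y_W$ other than $T_v$, and call the resulting function $X(T_v)$. Let $\sigma^2=\BE_{T_v}\|X\|^2$. For $c\in[m]$ and $\xi\in\Sigma^{\delta(v)}$, define the psd matrices
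\[
X_*=\BE_{T_v}X,\qquad X_{c,\xi}=\BE_{T_v}[X\mid T_v(c)=\xi].
\]
For each $c$, apply Lemma \ref{lem:store} to $X_*$ and $(X_{c,\xi})_\xi$, with $d=3$, $\Gamma=\Sigma$ and weight $\eta$. The new registers are the three port registers at $v$. Call the result $Y'(c)$, and let it be the value of $Y_{W'}$ at $b_v=c$ and the fixed arguments.

Contracting the new registers as prescribed gives $\BE_{T_v}[Y_W\mid\CT_v]$. Contracting the old registers commutes with this average. Since the tables are independent, the outcome is \eqref{eq:firstinv} for $W'$.

It remains to bound the norm. The entries of $T_v$ are independent and uniform, so Lemma \ref{lem:var} gives $\BE_{c,\xi}\|X_{c,\xi}-X_*\|^2\le2\sigma^2/m$. There are $(2\ell)^3$ values of $\xi$, and $\|X_*\|\le\sigma$. Using Lemma \ref{lem:store}, Minkowski's inequality and then Cauchy--Schwarz,
\begin{align*}
\big(\BE_c\|Y'(c)\|^2\big)^{1/2}
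&\le\sigma+\eta^{-6}\sum_\xi\big(\BE_c\|X_{c,\xi}-X_*\|^2\big)^{1/2}\\
&\le\sigma+\eta^{-6}(2\ell)^3\sqrt{2/m}\;\sigma=(1+8\sqrt2)\,\sigma\le16\sigma.
\end{align*}
The equality holds because $\eta^{-6}\ell^3=\lambda^{24}=\sqrt m$. Squaring and averaging over the fixed arguments gives $\rms{Y_{W'}}\le16\rms{Y_W}$.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:second}]
We use induction on $|F|$, starting with $L_\varnothing=Y$ from Claim \ref{claim:first}. Let $e\notin F$ and $F'=F\cup\{e\}$. Fix $b$, $a_F$, $j_F$ and $\pi_{E\setminus F'}$. Then $L_F$ becomes a function $X(\pi_e)$ of the bijection $\pi_e$ alone. Let $\sigma^2=\BE_{\pi_e}\|X\|^2$.

For $(s,t)\in\Sigma$, contract the two port registers on $e$ to obtain
\[
X^{s,t}(\pi_e)=X(\pi_e)[\varphi_\eta(s,t)\otimes\varphi_\eta(s,t)],\qquad X^*(\pi_e)=X(\pi_e)[\be_*\otimes\be_*].
\]
Let $y_{s,t}$ be the random variable $\pi_e(v,b_v,t)$, where $v=\hd(e,s)$. For $i\in[N]$, define the psd matrices
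\[
R_*=\BE_{\pi_e}X^*,\qquad R_{i,t,s}=\BE_{\pi_e}\big[X^{s,t}\mid y_{s,t}=i\big].
\]
For each pair $(i,t)$, apply Lemma \ref{lem:store} to $R_*$ and the two matrices $R_{i,t,\pm1}$, with $d=1$, $\Gamma=\{\pm1\}$ and weight $\theta$. The new register is the edge register of $e$. Call the result $L'(i,t)$, and let it be the value of $L_{F'}$ at $a_e=i$, $j_e=t$ and the fixed arguments.

We first check (a). The event $y_{z_e,j_e}=a_e$ is exactly $\CP_e$. So contracting the new register with $\varphi_\theta(z_e)$ gives
\[
R_{a_e,j_e,z_e}=\BE_{\pi_e}\big[L_F[\varphi_\eta(z_e,j_e)\otimes\varphi_\eta(z_e,j_e)]~\big|~\CP_e\big].
\]
Contract the remaining registers inside this expectation and apply (a) for $F$. Since $\pi_e$ is independent of $(T,\pi_F)$, we obtain (a) for $F'$.

For (b), fix $s\in\{\pm1\}$ and write
\begin{equation}\label{eq:split}
R_{i,t,s}-R_*=\BE_{\pi_e}\big[X^{s,t}-X^*\mid y_{s,t}=i\big]+\Big(\BE_{\pi_e}\big[X^*\mid y_{s,t}=i\big]-\BE_{\pi_e}X^*\Big).
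\end{equation}
The first term is small because the port registers have small weight. For each $t$ the variable $y_{s,t}$ is uniform on $[N]$, so Jensen's inequality and Lemma \ref{lem:read} give
\[
\BE_i\big\|\BE_{\pi_e}[X^{s,t}-X^*\mid y_{s,t}=i]\big\|^2\le\BE_{\pi_e}\|X^{s,t}-X^*\|^2\le(6\eta\sigma)^2.
\]
The second term is small because $X^*$ does not depend on $t$. The variables $y_{s,1},\dots,y_{s,\ell}$ are the values of a uniform bijection at $\ell$ distinct fixed points, so they are drawn from $[N]$ without replacement. By Lemmas \ref{lem:var} and \ref{lem:read},
\[
\BE_{i,t}\big\|\BE_{\pi_e}[X^*\mid y_{s,t}=i]-\BE_{\pi_e}X^*\big\|^2\le\frac2\ell\,\BE_{\pi_e}\|X^*\|^2\le\frac{2\sigma^2}\ell.
\]
As $\eta=\ell^{-1/2}=\theta^2$, these two estimates and \eqref{eq:split} imply
\[
\big(\BE_{i,t}\|R_{i,t,s}-R_*\|^2\big)^{1/2}\le(6+\sqrt2)\,\theta^2\sigma.
\]
Also $\|R_*\|\le\sigma$. Lemma \ref{lem:store} and Minkowski's inequality now give
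\[
\big(\BE_{i,t}\|L'(i,t)\|^2\big)^{1/2}\le\sigma+\theta^{-2}\cdot2(6+\sqrt2)\,\theta^2\sigma=(13+2\sqrt2)\,\sigma\le16\sigma.
\]
Squaring and averaging over the fixed arguments yields $\rms{L_{F'}}\le16\rms{L_F}$, which proves (b).
\end{proof}

\appendix

\section{Approximating the Matching Polytope}\label{sec:upper}

We record the well-known upper bound. Let $H$ have $n$ vertices and maximum degree $\Delta$, and let $0<\eps\le1$. Define $Q_\eps(H)$ by the non-negativity constraints, the degree constraints, and the odd set constraints for those $U$ with $3\le|U|\le1+1/\eps$ that induce a connected subgraph.

\begin{claim}
We have $\PM(H)\subseteq Q_\eps(H)\subseteq(1+\eps)\PM(H)$. The description of $Q_\eps(H)$ has at most $n(\Delta+1)^{2/\eps}$ inequalities, and at most $(\eps n)^{3/\eps}$ inequalities if $\eps\ge2/n$.
\end{claim}

\begin{proof}
The first inclusion is clear. For the second, take $x\in Q_\eps(H)$ and an odd set $U$. The degree constraints give $x(E_H(W))\le|W|/2$ for every set $W$. If $|U|>1+1/\eps$, this implies $x(E_H(U))\le(1+\eps)(|U|-1)/2$. Otherwise, $H[U]$ has a component of odd size. Adding the odd set constraint of that component (which is trivial for a single vertex) to the bounds $|W|/2$ for the other components gives $x(E_H(U))\le(|U|-1)/2$. So $x/(1+\eps)$ satisfies all of Edmonds' constraints.

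The inequalities correspond to distinct connected sets of at most $1+1/\eps$ vertices: single vertices, edges, and odd sets. Each such set is the set of vertices visited by a walk of $\lfloor2/\eps\rfloor$ steps that is allowed to pause, and there are at most $n(\Delta+1)^{2/\eps}$ such walks. If $\eps\ge2/n$, the number of sets is also at most
\[
\sum_{s\le2/\eps}\binom ns\le\Big(\frac{\mathrm e\,\eps n}2\Big)^{2/\eps}\le(\eps n)^{3/\eps}.\qedhere
\]
\end{proof}

\section{Proofs of Preliminary Propositions and Lemmas}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:fact}]
Let $K=\psi(\CL\cap\BS^r_+)$, and take a matrix of maximum rank in $\CL\cap\BS^r_+$. Its range contains the range of every other feasible matrix, since otherwise their average would have larger rank. If this range is zero, then $K$ is a point and $\prank(S)=1$. Otherwise we restrict to this range, and so may assume that $\CL$ contains a positive definite matrix.

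The affine function $g_i(X)=d_i-\langle c_i,\psi(X)\rangle$ has an infimum $\mu_i\ge0$ on $\CL\cap\BS^r_+$. Slater's condition holds, so semidefinite duality provides $A_i\in\BS^r_+$ with $g_i(X)=\mu_i+\tr(A_iX)$ for all $X\in\CL$. Choose $X_j\in\CL\cap\BS^r_+$ with $\psi(X_j)=x_j$. The block diagonal matrices $A_i\oplus\mu_i$ and $X_j\oplus1$ form a psd factorization of $S$ of size at most $r+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sqrt}]
Let $C=\sqrt X-\sqrt Y$ and $D=\sqrt X+\sqrt Y$, so that $X-Y=\frac12(CD+DC)$. Let $(u_i)$ be an orthonormal eigenbasis of $C$, with eigenvalues $\mu_i$. Both $D+C$ and $D-C$ are psd, so $u_i^\top Du_i\ge|\mu_i|$. Hence
\[
|u_i^\top(X-Y)u_i|=|\mu_i|\,u_i^\top Du_i\ge\mu_i^2.
\]
Summing the squares of these diagonal entries gives $\|X-Y\|^2\ge\sum_i\mu_i^4=\|C^2\|^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:var}]
It suffices to treat each entry separately, so let $X$ be a scalar. Subtracting the mean does not increase $\BE X^2$, so assume $\BE X=0$. Put
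\[
g_i(\xi)=\BE[X\mid y_i=\xi],\qquad Z_i=g_i(y_i),\qquad s=\sum_i\BE Z_i^2.
\]
We must show that $s\le2\,\BE X^2$.

Each $g_i$ sums to zero over $\Gamma$. For $i\ne i'$, independent sampling therefore gives $\BE Z_iZ_{i'}=0$. Sampling without replacement gives, with $q=|\Gamma|\ge t$,
\[
\BE Z_iZ_{i'}=-\frac1{q(q-1)}\sum_\xi g_i(\xi)g_{i'}(\xi)\le\frac{\BE Z_i^2+\BE Z_{i'}^2}{2(q-1)}.
\]
In both cases $\BE(\sum_iZ_i)^2\le2s$. Since $\BE XZ_i=\BE Z_i^2$, Cauchy--Schwarz gives
\[
s=\BE\Big[X\sum_iZ_i\Big]\le\sqrt{2s\,\BE X^2},
\]
and the bound follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pseudo}]
For $J\subseteq E$ let $\chi_J(z)=\prod_{e\in J}z_e$. Reversing an edge at $v$ changes the parity of the in-degree of $v$. So there is a sign $\tau_v$ such that $\tau_v\chi_{\delta(v)}(z)$ equals $1$ when this in-degree is odd and $-1$ when it is even. Thus
\[
\even=\tfrac12\sum_v\big(1-\tau_v\chi_{\delta(v)}\big).
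\]
Write $\tau(W)=\prod_{v\in W}\tau_v$. The graph $G$ is connected, so a cut $\delta(W)$ determines $W$ up to complementation, and at most one of the two sides has fewer than $h$ vertices. We may therefore define
\[
\pE[\chi_J]=\begin{cases}\tau(W)&\text{if }J=\delta(W)\text{ for some }W\text{ with }|W|<h,\\0&\text{otherwise,}\end{cases}
\]
and extend linearly. Taking $W=\varnothing$ and $W=\{v\}$ proves (a). The indicator function of a subcube is an average of functions $\pm\chi_J$, which proves (c).

For (b), let $D=\gamma h/5$. Call two sets $J,J'$ of size at most $D$ equivalent if $J\triangle J'$ is a cut. This is an equivalence relation because $\delta(W)\triangle\delta(W')=\delta(W\triangle W')$. For inequivalent sets, $\pE[\chi_J\chi_{J'}]=0$.

In each class fix a member $J_0$, and for every member $J$ write $J\triangle J_0=\delta(W_J)$ with $|W_J|\le h$. Expansion gives $|W_J|\le2D/\gamma=2h/5$. For $J,J'$ in the same class we have $J\triangle J'=\delta(W_J\triangle W_{J'})$ and $|W_J\triangle W_{J'}|<h$, so $\pE[\chi_J\chi_{J'}]=\tau(W_J)\tau(W_{J'})$. Consequently, for $p=\sum_{|J|\le D}p_J\chi_J$,
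\[
\pE[p^2]=\sum_{\text{classes }\mathcal C}\Big(\sum_{J\in\mathcal C}p_J\,\tau(W_J)\Big)^2\ge0.\qedhere
\]
\end{proof}

\end{document}
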